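\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[authoryear,square]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\ov}{\overline}

\title{\normalfont\LARGE A Non-K\"ahler Complex Structure on $\CC\PP^n$ for Every $n\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $n\ge3$ the smooth manifold $\CC\PP^n$ carries a
non-K\"ahler complex structure. It has the standard Chern classes, and it can
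be made standard outside an arbitrarily small neighbourhood of a line.
Starting from a Kleinian group isomorphic to $\ZZ/2*\ZZ/3$, we embed a compact
lamination by complex curves in projective space and identify a neighbourhood
of it with the exit set of a holomorphic horseshoe. We then replace the exit
set by the entrance set. The trace of this surgery is an $h$-cobordism, so the
smooth manifold does not change. The same construction gives non-K\"ahler
structures on Grassmannians, flag manifolds and projective toric manifolds of
dimension at least three.
\end{abstract}

\section{Introduction}

\citet[Problem~28]{Hir54} asked for all complex structures on the smooth
manifold $\CC\PP^n$. By \citet{HK57} and \citet{Yau77}, the standard structure
is the only K\"ahler one, and for $n\le2$ it is the only one of any kind.
Whether the K\"ahler hypothesis can be dropped for $n\ge3$ is a long-standing
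question; see \citep{Kot13} and \citep[Section~3]{Tos17}.

The first negative answer came from the complex structure on $S^6$ of
\citet{Alp26}, of which \citet{Eng26} gives a geometric account. As Hirzebruch
had noticed, blowing up a point of a complex six-sphere yields a nonstandard
$\CC\PP^3$. Further structures on $\CC\PP^3$ appear in \citep{LLZ26,Via26}, and
\citet{LXX26} recently obtained one on $\CC\PP^6$ with primitive first Chern
class. The examples we know in the literature are confined to these two
dimensions. Our main result settles the question in every dimension.

\begin{theorem}\label{thm:main}
For every $n\ge3$, the smooth manifold $\CC\PP^n$ admits a complex structure
that is not bimeromorphic to any compact K\"ahler manifold. This structure has
the standard Chern classes. It can be chosen to coincide with the standard
structure outside any given neighbourhood of a line.
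\end{theorem}

So uniqueness fails even when the Chern classes are prescribed. The proof
applies to a larger class of manifolds.

\begin{theorem}\label{thm:general}
Let $X$ be a projective manifold of dimension $n\ge3$. Suppose that there is a
rational map $\rho:\PP^N\dashrightarrow X$ which is a holomorphic submersion
outside an algebraic subset of codimension at least two. Then the smooth
manifold underlying $X$ admits a complex structure that has the same Chern
classes and is not bimeromorphic to any compact K\"ahler manifold.
\end{theorem}

The hypothesis holds for Grassmannians, manifolds of flags in a vector space,
projective toric manifolds, and all their blow-ups.

These results belong to the circle of questions around Yau's problem of
whether every closed almost complex manifold of real dimension at least six is
complex. Our starting point was the complex structure on $S^2\times S^4$ of
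\citet{GFL26}, which answers a question of \citet{Cal58} in genus zero; genus
one is treated in \citep{GTY26}. Guo, Fang and Lu modify a fibration by complex
tori, compute the homology of the result, and identify the smooth manifold by
a classification theorem. We keep the last two steps. In place of the
fibration we introduce a surgery that works in all dimensions and does not use
the six-sphere. We do not settle Yau's problem, Calabi's question in higher
genus, or the classification part of Hirzebruch's problem.

The closest earlier construction is that of \citet{Kat82} and \citet{KY86}.
They produce simply connected non-K\"ahler threefolds containing a
neighbourhood of a line in $\PP^3$, by an operation that replaces an elliptic
curve with a Hopf surface. Their examples have $b_3>0$. One can view this
operation as passing from one cross-section of a transversely holomorphic flow
to another, across a closed orbit of saddle type. Cross-sections of
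holomorphic flows as a source of complex manifolds go back to the
Calabi--Eckmann examples and their generalizations \citep{LN96}.

We replace the closed orbit by a suspended horseshoe. By a calculation of
\citet{BF77}, the homology added in crossing a suspended subshift with
transition matrix $A$ is given by the kernel and cokernel of $I-A$. For a
single orbit this matrix is $1-1=0$. For the full shift on two symbols it is
$1-2=-1$, and no homology is added. The main work is to find the exit set of a
holomorphic horseshoe inside projective space. Our model is the coding of the
geodesic flow of $\ZZ/2*\ZZ/3$ by the full two-shift, familiar from the modular
surface \citep{Ghy07}. Laminations were embedded in projective spaces by
\citet{Der08}; here we must also control the complex structure on a whole
neighbourhood of the lamination.

\vspace{3pt}
\noindent\textbf{The role of AI in this proof.} The argument was found and
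written by an AI system.

\vspace{3pt}
\noindent\textbf{Paper organization.}
Section~\ref{sec:sketch} states four propositions and deduces the theorems
from them. Section~\ref{sec:analytic} constructs the horseshoe and performs
the surgery. Section~\ref{sec:topology} shows that the trace is an
$h$-cobordism, and Section~\ref{sec:classes} treats the Chern classes and the
K\"ahler condition. Appendix~\ref{app} constructs the automorphic functions
used in Section~\ref{sec:analytic}.

\section{Proof sketch of the main theorem}\label{sec:sketch}

Write $D_r=\{x\in\CC:|x|<r\}$ and $D=D_1$. The M\"obius maps
\[
 g_1(x)=\frac{x}{20(x-20)},\qquad g_2(x)=\frac1{20}-\frac{x}{400}
\]
send $\ov D_3$ onto two disjoint discs in $D_{1/10}$, and
$10^{-3}<|g_i'|<10^{-2}$ on $\ov D_3$. Let $K\subset D_{1/10}$ be the Cantor
set with $K=g_1K\sqcup g_2K$. Its upper box dimension is at most
$d=\log2/\log100<1$. Put $i^*=3-i$, and for $x\in g_i\ov D_3$ and $y\in D$
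define
\[
 h_i(x,y)=(g_i^{-1}x,\;g_{i^*}y),\qquad \lambda_i(x)=g_i'(g_i^{-1}x).
\]
The maps $h_1,h_2$ are the two branches of a horseshoe with invariant set
$K\times K$. They expand $x$ and contract $y$.

Consider the planar domains
\[
 E=D_2\setminus(g_1\ov D\cup g_2\ov D),\qquad
 A_i=g_i(D_2\setminus\ov D)\subset E .
\]
Let $W$ be the quotient of $E\times K$ obtained by identifying $q$ with
$h_i(q)$ for $q\in A_i\times K$. The set $(E\cap\ov D)\times K$ contains
exactly one point of each class. Thus $W$ is a compact lamination by Riemann
surfaces, and it parametrizes the orbits in $D\times K$ that eventually leave
this set. We regard $\CC^2$ as the subspace $\zeta=0$ of $\CC^n$, with
coordinates $(x,y,\zeta)$.

\begin{definition}\label{def:chart}
A \emph{horseshoe chart} in a complex $n$-manifold $X$ consists of germs of
holomorphic maps $H_i:\CC^n\to\CC^n$ along $g_iD_2\times K$, for $i=1,2$, and
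a germ $\Psi:\CC^n\to X$ along $E\times K$, with the following properties.
\begin{enumerate}
\item[(H1)] $H_i$ restricts to $h_i$ on $\CC^2$. Its derivative on the normal
bundle of $\CC^2$ is invertible and has norm at most $1/2$.
\item[(H2)] $\Psi$ is locally biholomorphic, and $\Psi\circ H_i=\Psi$ as germs
along $A_i\times K$.
\item[(H3)] The induced map $W\to X$ is injective.
\end{enumerate}
\end{definition}

We identify $W$ with its image, which has Hausdorff dimension at most $2+d$.
The map $\Psi$ determines $H_i$ over the annulus $A_i$. The essential
requirement is that $H_i$ extends over the whole disc $g_iD_2$, although $\Psi$
does not.

\begin{proposition}[Existence of horseshoe charts]\label{prop:chart}
Every manifold $X$ as in Theorem~\ref{thm:general} has a horseshoe chart.
\end{proposition}

In the next three propositions, $X$ is a compact complex manifold of dimension
$n\ge3$ with a horseshoe chart. We fix a compact submanifold $T\subset X$ of
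codimension zero whose interior contains $W$; the choice $T=X$ is allowed. A
nowhere vanishing vector field is \emph{transversely holomorphic} if its local
orbit spaces carry complex structures that are preserved by holonomy.

\begin{proposition}[Holomorphic surgery]\label{prop:surgery}
There are a compact complex manifold $X'$ and a compact smooth cobordism $V$
from $X'$ to $X$ with a transversely holomorphic vector field. The field
enters along $X'$, leaves along $X$, and induces the complex structures of
both. Over a neighbourhood of $X\setminus\operatorname{int}T$, its flow makes
$V$ a product.
\end{proposition}

Let $V_T$ be the part of $V$ lying over $T$, and let $T'=V_T\cap X'$.

\begin{proposition}[Fundamental group and integral homology]\label{prop:top}
If $T$ is simply connected, then $T'$ and $V_T$ are simply connected and
$H_*(V_T,T;\ZZ)=H_*(V_T,T';\ZZ)=0$.
\end{proposition}

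\begin{proposition}[Characteristic classes and the K\"ahler condition]
\label{prop:classes}
The holomorphic tangent bundles of $X$ and $X'$ are, as smooth complex vector
bundles, restrictions of one bundle on $V$. The manifold $X'$ is not
bimeromorphic to a compact K\"ahler manifold.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
A manifold $X$ as in Theorem~\ref{thm:general} is unirational, hence simply
connected \citep{Ser59}. Choose a horseshoe chart and take $T=X$. By
Proposition~\ref{prop:top}, $V$ is a simply connected $h$-cobordism of
dimension $2n+1\ge7$. It is therefore a product \citep{Sma62}. Transport the
complex structure of $X'$ to $X$ along this product.
Proposition~\ref{prop:classes} then gives Theorem~\ref{thm:general}.

For $X=\PP^n$, take $\rho$ to be the identity. Since $2+d<4$, a general linear
subspace $\PP^{n-2}$ misses $W$. A one-parameter group of projective
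automorphisms contracts the complement of this subspace to a line. After
composing $\Psi$ with an automorphism, we may therefore suppose that $W$ lies
inside an arbitrarily small closed tubular neighbourhood $T$ of a given line.
This $T$ is simply connected. The relative $h$-cobordism theorem extends the
product structure outside $T$ to all of $V$, so the new complex structure is
standard outside $T$.
\end{proof}

We also check the examples listed after Theorem~\ref{thm:general}. For flags in
$\CC^r$, send an $r\times(r-1)$ matrix to the flag spanned by its initial
columns. This is a submersion outside the locus of deficient rank, which has
codimension two. Partial flag manifolds and Grassmannians are further
quotients.

A projective toric manifold with primitive ray generators $v_1,\dots,v_r$ is a
free torus quotient of the complement of a set of codimension at least two in
$\CC^r$ \citep{Cox95}. Choose positive integers $d_j$ with $\sum d_jv_j=0$, and
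let the $j$-th coordinate be the Fermat polynomial of degree $d_j$ in three
variables of its own. This defines a map from $\PP^{3r-1}$ with the required
property. Finally, the hypothesis passes to blow-ups, because the preimage of
the centre under a submersion has codimension at least two.

\section{The analytic construction}\label{sec:analytic}

We first map a hypersurface of the model to $X$. We then extend this map in
the remaining direction and correct it so that the transition maps extend
over the two discs. This proves Proposition~\ref{prop:chart}. The last
subsection proves Proposition~\ref{prop:surgery}.

\subsection{Automorphic functions}

Let $Q=\ov D_3\setminus(g_1D_{1/2}\cup g_2D_{1/2})$. This compact set contains
$\ov E$ in its interior. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Automorphic functions]\label{lem:auto}
The maps $h_i$ preserve the form $dx\wedge dy/(1-xy)^2$. For arbitrarily large
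integers $k$, there is a holomorphic map $s$ from a neighbourhood of
$Q\times D_{1/10}$ to some $\CC^{M+1}\setminus\{0\}$ such that
\[
 s\circ h_i=\lambda_i^k\,s
 \qquad\text{on } g_i(\ov D_3\setminus D_{1/2})\times D_{1/10}.
\]
Its projectivization is an immersion at each point of $Q\times K$ and induces
an injective map on $W$.
\end{lemma}

We fix such a $k$, larger than a constant that depends only on $g_1$, $g_2$
and $n$. The constant is specified in Lemma~\ref{lem:extension}. Introduce a
variable $z\in\CC^{n-3}$, absent when $n=3$, and extend $h_i$ by
\[
 h_i(x,y,z)=(g_i^{-1}x,\;g_{i^*}y,\;\lambda_i(x)^kz).
\]

\subsection{An invariant hypersurface}

Let $\mathcal C\subset\CC^{N+1}\setminus\{0\}$ be the cone over the Zariski
open set where $\rho$ is a holomorphic submersion. We also write $\rho$ for the
induced submersion $\mathcal C\to X$. For a linear map
$\alpha:\CC^{M+1}\oplus\CC^{n-3}\to\CC^{N+1}$, put
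\[
 \widehat\psi(x,y,z)=\alpha\bigl(s(x,y),z\bigr),\qquad
 \psi=\rho\circ\widehat\psi .
\]
Then $\widehat\psi\circ h_i=\lambda_i^k\widehat\psi$, and hence
$\psi\circ h_i=\psi$ wherever $\psi$ is defined.

\begin{lemma}[General position]\label{lem:position}
For almost every $\alpha$, the map $\psi$ is defined and is an immersion at
each point of $Q\times K\times\{0\}$, and it induces an injective map
$W\to X$.
\end{lemma}

\begin{proof}
At a point $q\in Q\times K\times\{0\}$, the vector $(s,z)$ and its $n-1$ first
derivatives are linearly independent. Their images under $\alpha$ can
therefore be prescribed freely. The condition
$\widehat\psi(q)\notin\mathcal C$ has complex codimension at least two.
When $\widehat\psi(q)\in\mathcal C$, the differential $d\psi_q$ is an arbitrary
linear map $\CC^{n-1}\to T_{\psi(q)}X$, because $\rho$ is a submersion. The
noninjective maps have complex codimension two.

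Similarly, two distinct points of $W$ give linearly independent vectors $s$.
The maps $\alpha$ for which $\psi$ is defined at both points and identifies
them form a set of complex codimension $n\ge3$.

Locally, each of these bad sets is the image of a fixed set under a linear
automorphism that depends holomorphically on the point or pair of points. The
points range over a set of upper box dimension at most $2+d<4$, and the pairs
over one of upper box dimension at most $4+2d<6$. The union of all the bad
sets thus has Hausdorff dimension smaller than the real dimension of the space
of linear maps.
\end{proof}

Fix such an $\alpha$. Let $Y_j$ be the union of the $2^j$ discs
$g_{i_1}\cdots g_{i_j}D$. These sets shrink to $K$ and satisfy
$\ov Y_{j+1}\subset Y_j$. Choose $j$ large and rescale $z$, so that $\psi$ is
an immersion on $Q\times U^+$, where
\[
 U^+=Y_{j-1}\times D_2^{\,n-3},\qquad U=Y_j\times D^{n-3}.
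\]
For each $x$, the $(y,z)$-components of $h_i$ send $\ov U$ into $U$.

\subsection{The normal direction}

Since the base locus has codimension at least two, $\rho^*K_X^{-1}$ is
isomorphic to $\cO(e)$ for some integer $e$. On a general line,
$\rho^*T_X(-1)$ is a quotient of the globally generated bundle
$T_{\PP^N}(-1)$. Hence $e\ge n$, and
\begin{equation}\label{eq:m}
 m:=(e-n+3)k\ge3k .
\end{equation}
For $X=\PP^n$ and $\rho=\mathrm{id}$, we have $m=4k$. The isomorphism provides
nonzero volume forms $\omega_v\in K_{X,\rho(v)}$, depending holomorphically on
$v\in\mathcal C$, with $\omega_{cv}=c^e\omega_v$.

The manifold $\operatorname{int}Q\times U^+$ is Stein. On it, the linear
functional of $\nu\in\CC^{N+1}$ on the left of the next equation is holomorphic
and nowhere zero. By Cartan's Theorem~B, there is a holomorphic map $\nu$ with
\begin{equation}\label{eq:volume}
 \omega_{\widehat\psi}\bigl(\psi_x,\psi_y,\psi_{z_1},\dots,\psi_{z_{n-3}},
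 d\rho_{\widehat\psi}(\nu)\bigr)=(1-xy)^{-2}.
\end{equation}
Write $q=(x,y,z)$, let $w$ be one more coordinate, and put
\[
 \Psi_0(q,w)=\rho\bigl(\widehat\psi(q)+w\nu(q)\bigr).
\]
This map is locally biholomorphic along $w=0$. Since $\psi\circ h_i=\psi$,
there is a unique holomorphic germ $F_i$ along
$\ov A_i\times\ov U\times\{0\}$ such that
\[
 \Psi_0\circ F_i=\Psi_0,\qquad F_i(q,0)=(h_i(q),0).
\]
Compare \eqref{eq:volume} at $q$ and at $h_i(q)=(x',y',z')$. The homogeneity of
$\omega$ gives
\[
 (1-x'y')^{-2}\det dF_i(q,0)=\lambda_i^{ek}(1-xy)^{-2}.
\]
By Lemma~\ref{lem:auto}, the $(x,y)$-part of the Jacobian cancels the two
quadratic factors. The $z$-part is $\lambda_i^{(n-3)k}$. The derivative of
$F_i$ normal to $w=0$ is therefore $\lambda_i^m$.

Call a $\CC^n$-valued holomorphic map \emph{of higher order} if its first $n-1$
components are divisible by $w$ and its last component is divisible by $w^2$.
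We have shown that $F_i-L_i$ is of higher order, where
\[
 L_i(q,w)=\bigl(h_i(q),\lambda_i(x)^mw\bigr).
\]
The map $L_i$ is defined over the whole disc $g_iD_2$, whereas $F_i$ is defined
only near $\ov A_i$.

\subsection{Extension across the two discs}

Let $\delta_t(q,w)=(q,tw)$ and $F_{i,t}=\delta_t^{-1}F_i\delta_t$. For small
$t$, these maps are defined on a fixed neighbourhood of
$\ov A_i\times\ov U\times\ov D$. They depend holomorphically on $t$, including
at $t=0$, where $F_{i,0}=L_i$.

\begin{lemma}[Extension of the transition maps]\label{lem:extension}
Suppose that $k$ is sufficiently large. For every small $t$, there is a bounded
holomorphic map $v$ of higher order on
$(\CC\setminus(g_1\ov D\cup g_2\ov D))\times U\times D$ with the following
property. If $\Phi=\mathrm{id}+v$, then
\[
 H_i=\Phi^{-1}\circ F_{i,t}\circ\Phi
\]
extends holomorphically from $A_i\times U\times D$ to $g_iD_2\times U\times D$.
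The difference $H_i-L_i$ is of higher order and tends uniformly to zero with
$t$.
\end{lemma}

\begin{proof}
A bounded holomorphic function $f$ on $A_i$ is uniquely a sum $f^++f^-$, where
$f^+$ is holomorphic on $g_iD_2$, and $f^-$ is holomorphic on
$\PP^1\setminus g_i\ov D$ and vanishes at infinity. Both projections are
bounded in the supremum norm, by a constant depending only on $A_i$. We apply
them componentwise, with $(y,z,w)$ as parameters. They preserve the class of
maps of higher order.

Let $\mathcal B_i$ be the Banach space of bounded holomorphic maps of higher
order on $(\PP^1\setminus g_i\ov D)\times U\times D$ that vanish at $x=\infty$.
For $(v_1,v_2)\in\mathcal B_1\oplus\mathcal B_2$, put $v=v_1+v_2$ and
$\Phi=\mathrm{id}+v$. The set $L_i(\ov A_i\times\ov U\times\ov D)$ is a compact
subset of the domain of $\Phi$: its $x$-coordinates satisfy $1\le|x|\le2$, and
its other coordinates lie in $U\times D$. For small $v$, the inverse
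$\Phi^{-1}$ is therefore defined on a fixed neighbourhood of this set.

It follows that $H_i(t,v)=\Phi^{-1}F_{i,t}\Phi$ is defined and bounded on
$A_i\times U\times D$ for small $(t,v)$, and depends holomorphically on
$(t,v)$. The difference $H_i(t,v)-L_i$ is of higher order. Define
\[
 \mathcal E_i(t,v)=\Bigl[(dL_i)^{-1}\bigl(H_i(t,v)-L_i\bigr)\Bigr]^-,
\]
where $dL_i$ is evaluated at the source point. Formula \eqref{eq:inverse} below
shows that multiplication by $dL_i$ or its inverse preserves the class of maps
of higher order. Hence $\mathcal E=(\mathcal E_1,\mathcal E_2)$ is a
holomorphic map into $\mathcal B_1\oplus\mathcal B_2$, and $\mathcal E(0,0)=0$.

The function $v_{i^*}$ is holomorphic on $g_iD_2$, so $v^-=v_i$ on $A_i$. The
derivative of $\mathcal E_i$ in $v$ at the origin is thus
\begin{equation}\label{eq:linear}
 (v_1,v_2)\longmapsto v_i-\bigl[(dL_i)^{-1}(v\circ L_i)\bigr]^- .
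\end{equation}
Write $\lambda=\lambda_i(x)$ and $\lambda'=d\lambda/dx$. For a vector
$\eta=(\eta^x,\eta^y,\eta^z,\eta^w)$,
\begin{equation}\label{eq:inverse}
 (dL_i)^{-1}\eta=\Bigl(\lambda\eta^x,\ \frac{\eta^y}{g_{i^*}'(y)},\
 \lambda^{-k}\eta^z-k\lambda'z\,\eta^x,\
 \lambda^{-m}\eta^w-m\lambda'w\,\eta^x\Bigr).
\end{equation}
Take $\eta=v\circ L_i$. The last coordinate of $L_i$ has modulus at most
$|\lambda|^m$. The Schwarz lemma in that coordinate gives
\[
 |\eta^x|,\ |\eta^y|,\ |\eta^z|\le|\lambda|^m\sup|v|,
 \qquad |\eta^w|\le|\lambda|^{2m}\sup|v|.
\]
Since $|\lambda|<1/100$, the second term of \eqref{eq:linear} has operator norm
at most
\[
 Cm\,100^{-(m-k)}\le Cm\,100^{-2m/3},
\]
by \eqref{eq:m}. The constant $C$ depends only on $g_1$, $g_2$ and $n$. In
particular it is independent of $k$, $s$, $\alpha$ and $U$. We require $k$ to
be so large that this bound is less than $1/2$ for every $m\ge3k$.

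The derivative of $\mathcal E$ in $v$ is then invertible. The implicit function
theorem gives $v=v(t)$ with $v(0)=0$ and $\mathcal E(t,v(t))=0$. This equation
says that $(dL_i)^{-1}(H_i-L_i)$ equals its positive part, which is holomorphic
over $g_iD_2$ and tends uniformly to zero with $t$. Both $L_i$ and $dL_i$ are
holomorphic and bounded there, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chart}]
Choose a small $t\ne0$. Put $\zeta=(z,w)$ and
$\Psi=\Psi_0\circ\delta_t\circ\Phi$, and take $H_i$ from
Lemma~\ref{lem:extension}. On $w=0$, the map $H_i$ equals $L_i$. Its derivative
normal to $\CC^2$ is triangular. The diagonal entries are $\lambda_i^k$ and
$\lambda_i^m$, and the remaining entries tend uniformly to zero with $t$. This
proves (H1).

The map $\Phi$ fixes $w=0$ pointwise and has unipotent derivative there. Hence
$\Psi$ is locally biholomorphic along $E\times K$. Along $A_i\times K$,
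\[
 \Psi\circ H_i=\Psi_0\circ F_i\circ\delta_t\circ\Phi=\Psi,
\]
which proves (H2). Finally, $\Psi=\psi$ on $E\times K$, so
Lemma~\ref{lem:position} gives (H3).
\end{proof}

\subsection{The surgery}\label{sec:surgery}

Now let $X$ be any compact complex manifold with a horseshoe chart. The maps
$H_1,H_2$ together define an open embedding $H:\mathcal U\to\CC^n$ on a small
neighbourhood $\mathcal U$ of $(g_1\ov D\cup g_2\ov D)\times K$. The set
$\Lambda=K\times K$ is invariant. By (H1) it is hyperbolic, with unstable
direction $\partial_x$ and with stable manifolds of complex dimension $n-1$.

Near $\Lambda$, the map $H$ uniformly contracts $|\zeta|$. A point whose
backward orbit stays near $\Lambda$ therefore has $\zeta=0$, and then it lies in
$D\times K$. If its forward orbit also stays near $\Lambda$, it lies in
$\Lambda$. Conversely, $H^{-1}$ maps $D\times K$ into itself, and every
backward orbit there approaches $\Lambda$.

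Form the suspension of $H$ from $\CC^n\times(0,1)$ by attaching
$\mathcal U\times\{1\}$ and $H(\mathcal U)\times\{0\}$ and identifying them
through $H$. The field along the interval factor is transversely holomorphic.
The suspension $\widehat\Lambda$ of $\Lambda$ is an isolated invariant set.

By \citet{CE71}, any neighbourhood of an isolated invariant set of a smooth
flow contains an isolating block. This is a compact smooth neighbourhood with
the same maximal invariant set, such that an orbit meeting the boundary either
enters transversely, leaves transversely, or is tangent from outside. Choose a
small block $\cN_0$ for $\widehat\Lambda$. The time that an orbit segment spends
in $\cN_0$ is a continuous function with values in $[0,\infty]$, and it is
smooth where it is finite and positive.

Let $Z^u$ be the set of points whose backward orbit stays in $\cN_0$, and let
$Z^s$ be the corresponding set for forward orbits. Their intersections $W^u$
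and $W^s$ with $\partial\cN_0$ are compact subsets of the open exit face and
the open entrance face, respectively. These faces are transverse to the flow,
so they are complex $n$-manifolds.

\begin{proof}[Proof of Proposition~\ref{prop:surgery}]
Consider an orbit in $(D\times K)\setminus\Lambda$. Its suspension lies in
$\cN_0$ for all sufficiently negative times, and it first leaves $\cN_0$ at a
point of $W^u$. Afterwards the orbit reaches $(E\cap\ov D)\times K$. This gives
a bijection $W^u\to W$.

Following the flow and then applying $\Psi$ gives, at each point of $W^u$, a
biholomorphic germ from the exit face to $X$. The number of iterates used can
jump by one as the point varies. It does so only when the orbit passes through
some $A_i\times K$, and there the two germs agree by (H2). We obtain a locally
biholomorphic map $\chi$ from a neighbourhood of $W^u$ in the exit face to $X$.
By (H3), $\chi$ is injective on the compact set $W^u$, hence on a smaller
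neighbourhood.

Choose a large regular value $\tau$ of the transit time on the exit face. Let
$\cN\subset\cN_0$ be the union of the orbit segments of length at least $\tau$,
including the infinite ones. It is a compact manifold with corners. Its
boundary consists of an entrance face $\cN^{\rm in}$, an exit face
$\cN^{\rm out}$, and the segments of length exactly $\tau$, which form a product
$\partial\cN^{\rm out}\times[0,\tau]$. As $\tau$ increases, $\cN^{\rm out}$
shrinks to $W^u$. We may thus assume that $\chi$ embeds $\cN^{\rm out}$ in the
interior of $T$. Define
\[
 V=\cN\ \cup\
 \bigl(X\setminus\chi(\operatorname{int}\cN^{\rm out})\bigr)\times[0,\tau],
\]
gluing along $\partial\cN^{\rm out}\times[0,\tau]$.

The orbit segments of length close to $\tau$, rescaled to length $\tau$,
provide a smooth collar for the gluing. After this reparametrization, the flow
on $\cN$ matches the field along the interval factor. The transverse complex
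structures agree because $\chi$ is holomorphic. The outgoing boundary of $V$ is
$X$. The incoming boundary $X'$ is a closed manifold transverse to the flow,
and so it is a compact complex manifold.
\end{proof}

The flow also gives a biholomorphism
\begin{equation}\label{eq:complements}
 X'\setminus W^s\cong X\setminus W .
\end{equation}

\section{Fundamental group and integral homology}\label{sec:topology}

This section proves Proposition~\ref{prop:top}. We assume throughout that $T$
is simply connected.

\subsection{The fundamental group}

We use the following form of general position. In a manifold of real dimension
$r$, a smooth map of a compact $j$-dimensional manifold can be perturbed to
miss a closed set of Hausdorff dimension less than $r-j$.

The sets $W$ and $Z^u$ have Hausdorff dimension less than $3$ and $4$,
respectively. To estimate $W^s$, recall that a point whose forward orbit stays
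near the locally maximal hyperbolic set $\Lambda$ lies on a local stable
manifold \citep[Chapters~6 and~18]{KH95}. These manifolds are graphs over the
$(y,\zeta)$-directions with bounded slopes. The unstable derivative on
$\Lambda$ exceeds $100$. Consequently, nearby graphs with the same first $j$
forward symbols lie within $C\,50^{-j}$ of each other. There are $2^j$ such
words, so
\[
 \dim_H W^s\le2n-2+\frac{\log2}{\log50}<2n-1 .
\]

Since $2+\dim_HW<2n$, the space $T\setminus W$ is simply connected. Every loop
in $T'$ can be moved off $W^s$, so $T'$ is simply connected by
\eqref{eq:complements}. Every loop in $V_T$ can be moved off $Z^u$, and the
backward flow then carries it into $T'$. Hence $V_T$ is simply connected.

\subsection{The relative homology}

The calculation below is the case of \citep{BF77} that we need. We include it
for completeness, using \v Cech cohomology with integer coefficients.

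Let $\varphi_t$ be the forward flow on $V_T$, stopped on reaching $T$. The
compact sets $\varphi_t(V_T)$ decrease to $T\cup Z^u$ as $t\to\infty$. Each
inclusion $\varphi_t(V_T)\subset V_T$ is a homotopy equivalence relative to $T$.
By continuity of \v Cech cohomology,
\begin{equation}\label{eq:cech}
 H^*(V_T,T)\cong\check H^*(T\cup Z^u,T)\cong H_c^*(Z^u\setminus W^u).
\end{equation}

The inverse of $H$ restricts to an open embedding
\[
 \iota:D\times K\longrightarrow D\times K,\qquad
 \iota(x,g_{i^*}y)=(g_ix,y).
\]
Let $\mathcal D$ be the direct limit of copies of $D\times K$ under $\iota$. It
is a locally compact Hausdorff space, and $\iota$ induces a homeomorphism of
it. The mapping torus $\mathcal T$ of this homeomorphism is the complete
unstable set of $\widehat\Lambda$. It contains $Z^u$, and each orbit outside
$\widehat\Lambda$ leaves $Z^u$ exactly once, through $W^u$. Thus $\mathcal T$ is
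obtained from $Z^u$ by attaching the collar $W^u\times[0,\infty)$. Rescaling
along the flow shows that $\mathcal T$ is homeomorphic to $Z^u\setminus W^u$.

The compactly supported cohomology of $D\times K$ is concentrated in degree
two, where it is the group $C(K,\ZZ)$ of locally constant functions. Since
$g_1$ and $g_2$ preserve orientation, extension by zero along $\iota$ is the
operator
\[
 (\iota_!u)(y)=u(g_1y)+u(g_2y).
\]
Every locally constant function becomes constant after finitely many
applications of $\iota_!$, and constants are multiplied by two. Therefore
$H_c^*(\mathcal D)$ is concentrated in degree two, where it equals $\ZZ[1/2]$,
and the monodromy is multiplication by two. The Wang sequence reduces to
\[
 0\longrightarrow H_c^2(\mathcal T)\longrightarrow\ZZ[1/2]
 \xrightarrow{\ 1-2\ }\ZZ[1/2]\longrightarrow H_c^3(\mathcal T)
 \longrightarrow0,
\]
and all other groups $H_c^j(\mathcal T)$ vanish. Hence $H_c^*(\mathcal T)=0$.

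\begin{proof}[Proof of Proposition~\ref{prop:top}]
The fundamental groups were computed above. Equation \eqref{eq:cech} now gives
$H^*(V_T,T)=0$. The relative homology groups are finitely generated, so
$H_*(V_T,T)=0$ by the universal coefficient theorem. The side boundary of $V_T$
is a product, and Poincar\'e--Lefschetz duality gives $H_*(V_T,T')=0$.
\end{proof}

\section{Characteristic classes and the K\"ahler condition}\label{sec:classes}

We use the theorem of \citet{Iva92}: a meromorphic map from a domain in a Stein
manifold to a compact K\"ahler manifold extends meromorphically to the envelope
of holomorphy of the domain.

\begin{proof}[Proof of Proposition~\ref{prop:classes}]
The quotient of $TV$ by the direction of the flow is a complex vector bundle of
rank $n$. It restricts to the holomorphic tangent bundles of $X$ and $X'$. This
proves the first assertion.

Let $y_0$ be the fixed point of $g_2$ in $D$. Then $p=(0,y_0,0)$ is a fixed
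point of $H_1$. Its local stable manifold is a holomorphic graph over the
coordinates $(y,\zeta)$. For large $j$ and small $r$, let $\Sigma$ be the part
of this graph over the polydisc $g_2^jD\times D_r^{\,n-2}$. Regard $\Sigma$ as a
subset of the suspension. Its forward orbits stay in the interior of $\cN$ and
approach the closed orbit through $p$.

The intersection $\Sigma\cap Z^u$ is contained in the compact set $K_0$ given
by $y\in g_2^jK$ and $\zeta=0$. Following the flow backwards to $X'$ defines a
holomorphic immersion
\[
 \Theta:\Sigma\setminus K_0\longrightarrow X',
\]
which takes the same value at points of the same $H$-orbit. The set
$\Sigma\setminus K_0$ is connected and $\dim_\CC\Sigma=n-1\ge2$. By Hartogs'
theorem, its envelope of holomorphy is $\Sigma$.

Suppose that $X'$ is bimeromorphic to a compact K\"ahler manifold. Then there is
a modification $X''\to X'$ with $X''$ K\"ahler, which is an isomorphism over the
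complement of a subset of codimension at least two. Since $\Theta$ has rank
$n-1$, it lifts to a meromorphic map into $X''$. Ivashkovich's theorem extends
this lift, and hence $\Theta$, meromorphically over $\Sigma$. The graph of the
extension has finite volume over a compact neighbourhood $\Sigma_0$ of $p$. For
any Hermitian form $\sigma$ on $X'$, we obtain
\[
 \int_{\Sigma_0\setminus K_0}\Theta^*\sigma^{n-1}<\infty .
\]

On the other hand, choose a small ball $O\subset\Sigma\setminus\{\zeta=0\}$
whose forward images under $H$ are pairwise disjoint. For all large $l$, the set
$H^l(O)$ lies in $\Sigma_0\setminus K_0$. By invariance of $\Theta$, each such
set contributes the same positive number $\int_O\Theta^*\sigma^{n-1}$ to the
integral. This is a contradiction.
\end{proof}

\appendix
\section{A proof of the lemma on automorphic functions}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:auto}]
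\smallskip
\noindent\emph{The group.}
The M\"obius maps
\[
 a(x)=\frac1x,\qquad b(x)=\frac1{20(1-20x)}
\]
have orders two and three, and $g_1=ba$, $g_2=b^{-1}a$. Let
$B=\PP^1\setminus\ov D$. The map $a$ interchanges $B$ and $D$. The map $b$
cyclically permutes the three discs $B$, $g_1D$ and $g_2D$, whose closures are
disjoint. Let $P$ be the closed complement of these three discs.

By Klein's combination theorem \citep[Chapter~VII]{Mas88}, the group
$\Gamma=\langle a,b\rangle$ is discrete and is the free product $\ZZ/2*\ZZ/3$.
The translates of $P$ tile its domain of discontinuity
\[
 \Omega=\PP^1\setminus(K\cup aK)
\]
in the pattern of a trivalent tree. The stabilizer of $P$ is $\langle b\rangle$,
and the other tiles meeting $P$ are the three tiles $b^jaP$. In particular,
$\Omega/\Gamma$ is compact. Since $0\in K$, we have $\Omega\subset\CC$, and
clearly $Q\subset\Omega$.

Let $\Gamma$ act on $\Omega\times\PP^1$ by
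\[
 \gamma\cdot(x,y)=(\gamma x,\;a\gamma a\,y).
\]
This is the diagonal action written in the coordinates $(x,1/y)$. It therefore
preserves the curve $\Delta=\{xy=1\}$ and the form $dx\wedge dy/(1-xy)^2$.
Because $ag_i^{-1}a=g_{i^*}$, the element $g_i^{-1}$ acts as $h_i$. This proves
the first assertion.

\smallskip
\noindent\emph{The lamination in the quotient.}
Suppose that $\gamma\ne1$ carries a point of $(E\cap\ov D)\times K$ into the
same set. The first coordinate gives $\gamma P\cap P\ne\varnothing$, so
$\gamma=b^{\pm1}$ or $\gamma=b^jab^l$ with $j,l\in\ZZ/3$. The second coordinate
gives $\gamma B\cap B\ne\varnothing$, because $aK\subset B$. This excludes
$b^{\pm1}$ and $a$.

If $l\ne0$, then $ab^lB\subset B$, which forces $j=0$. The remaining
possibilities are $\gamma=g_i^{\pm1}$. These are also excluded, since $g_i$ maps
$\ov D$ onto a set disjoint from $E$.

Hence $W$ injects into $S=(\Omega\times\PP^1)/\Gamma$, and the points of
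$(E\cap\ov D)\times K$ have trivial stabilizers. Each point of $Q\times K$
either lies in this set or is moved into it by one of the maps $h_i^{\pm1}$.
The quotient map to $S$ is therefore locally biholomorphic along $Q\times K$.

\smallskip
\noindent\emph{The projective embedding.}
Let $\Gamma_0$ be the kernel of $\Gamma\to\ZZ/2\times\ZZ/3$. It is free of rank
two, and $C=\Omega/\Gamma_0$ is a compact Riemann surface of genus two. The
quotient $S_0=(\Omega\times\PP^1)/\Gamma_0$ is a ruled surface over $C$, and
$\Delta$ descends to a section.

For large $j$, the line bundle $\cO(\Delta)\otimes K_C^{\,j}$ on $S_0$ is ample.
It is equivariant for the finite group $\Gamma/\Gamma_0$. All sufficiently
large and divisible powers of it therefore descend to very ample bundles on
$S$. Off $\Delta$, the $l$-th power is equivariantly isomorphic to the pullback
of $K_C^{\,k}$, where $k=jl$.

Write a basis of invariant sections of such a power as $s(x,y)\,dx^k$ on the
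complement of $\Delta$. This complement contains a neighbourhood of
$Q\times D_{1/10}$. Invariance means that
\[
 s\bigl(\gamma\cdot(x,y)\bigr)\,\gamma'(x)^k=s(x,y).
\]
Taking $\gamma=g_i^{-1}$ gives $s\circ h_i=\lambda_i^ks$. The projectivization
of $s$ is the restriction of a projective embedding of $S$, composed with the
quotient map. The preceding step now gives the remaining assertions.
\end{proof}

\end{document}
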